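\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{problem}[theo]{Riemann-Hilbert Problem}
\renewcommand{\d}{\mathrm d}
\newcommand{\im}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\km}{\mathrm k}
\newcommand{\D}{\mathsf D}
\newcommand{\Ag}{\mathfrak A}
\newcommand{\Ai}{\mathrm{Ai}}
\newcommand{\ff}{\mathsf f}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[A Painlev\'e II law at the edge of an electron gas]{A new Painlev\'e II law at the edge of an interacting electron gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider ground states of spin-$\frac12$ fermions on a line in a slowly varying trap, with an arbitrary finite-range repulsion which includes an on-site term. The Hubbard chain is a special case. We determine the joint scaling limit of the positions and spins at the edge of the gas. The positions converge to the Airy point process. The spins become independent of the positions and converge to the ground state of Baxter's corner Hamiltonian $\sum_k k\,\vec\sigma_k\cdot\vec\sigma_{k+1}$. We show that this state is unique and compute it from a Riemann-Hilbert problem: its first $n$ spins all point up with probability $2^{-n^2}$. As a consequence the rightmost spin-up electron follows a new universal distribution, a Gaussian average of the determinants $\det(I-\gamma K_{\Ai})$ over the circle $|1-\gamma|=1$. Its left tail is governed by the elliptic transition asymptotics of the second Painlev\'e transcendent.
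\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $a_1>a_2>\ldots$ be the Airy point process, i.e. the determinantal process with kernel $K_{\Ai}(x,y)=\int_0^\infty\Ai(x+s)\Ai(y+s)\,\d s$, and let $\mathcal N(x)$ be the number of its points in $(x,\infty)$. Tracy and Widom \cite{TW} showed that for $0\le\gamma\le1$
\begin{equation}\label{TW}
F(x;\gamma)\equiv\E\big[(1-\gamma)^{\mathcal N(x)}\big]=\det\big(I-\gamma K_{\Ai}\big)\Big|_{L^2(x,\infty)}=\exp\left[-\int_x^\infty(y-x)u^2(y;\gamma)\,\d y\right],
\end{equation}
where $u''=xu+2u^3$ and $u\sim\sqrt\gamma\,\Ai(x)$ at $+\infty$. For $\gamma=1$ this is the Hastings-McLeod solution \cite{HM}, and $F(x;1)$ is the Tracy-Widom distribution. For $\gamma<1$ it is an Ablowitz-Segur solution \cite{SA}. Bothner \cite{B} proved that Jacobi elliptic functions connect the two behaviors when $x\to-\infty$ and $-\ln(1-\gamma)$ is proportional to $(-x)^{3/2}$. See \cite{BB} for further results on the determinant.

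Much of the interest in these functions comes from their expected universality. One wants to know which systems without determinantal structure they describe. One may also ask whether such a system ever selects the elliptic regime by itself, with no parameter $\gamma$ tuned by hand. We address both questions for the one-dimensional electron gas.

For trapped fermions without interaction, the Airy process at the edge is well understood \cite{Ei,DL}. St\'ephan \cite{St} argued, with numerical support, that it survives interactions because the edge is dilute. For electrons there is more to determine, since each particle carries a spin. A dilute or strongly repulsive gas is expected to behave as spinless fermions which carry a Heisenberg chain \cite{OS,DB,VF}. The energy of the homogeneous dilute gas is treated on this basis in \cite{ARS}, the couplings in a harmonic trap are approximated in \cite{LM}, and the boundary of a trapped Hubbard chain is studied numerically in \cite{ACV}. To our knowledge the state of the spins at the edge has not been identified before, even heuristically. It turns out to be universal and exactly computable.

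\subsection{Statement of results for the spin chain}
Let $\Ag_n$ be the algebra of operators on $(\C^2)^{\otimes n}$ and $\Ag$ the norm closure of $\bigcup_n\Ag_n$. We write $\vec\sigma_k=(\sigma^1_k,\sigma^2_k,\sigma^3_k)$ for the Pauli matrices in the $k$-th factor and $P_k=\frac12(1+\vec\sigma_k\cdot\vec\sigma_{k+1})$ for the transposition of the factors $k,k+1$. The formal sum
\begin{equation}\label{corner}
\D=\sum_{k=1}^\infty kP_k
\end{equation}
is the generator of the corner transfer matrix \cite{Bax}, also known as the lattice boost \cite{Th}. As usual \cite{BR}, a state $\omega$ on $\Ag$ is called a \emph{ground state} of $\D$ if
\begin{equation}\label{gs}
\omega\big(A^*[\D,A]\big)\ge0\qquad\text{for all }A\in\textstyle\bigcup_n\Ag_n .
\end{equation}
The commutator is a finite sum. No symmetry or boundary condition is imposed on $\omega$.

\begin{theo}\label{thm:corner}
The Hamiltonian \eqref{corner} has exactly one ground state $\omega_{\rm c}$. It is computed by the recursion of Proposition \ref{prop:rec} below, and
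\begin{equation}\label{efp}
\omega_{\rm c}\left(\prod_{k=1}^n\frac{1\pm\sigma^3_k}2\right)=2^{-n^2},\qquad n\ge1 .
\end{equation}
\end{theo}

For instance, the recursion gives
\[
\omega_{\rm c}(\vec\sigma_1\cdot\vec\sigma_2)=-\tfrac94,\qquad \omega_{\rm c}(\vec\sigma_2\cdot\vec\sigma_3)=-\tfrac{99}{64},\qquad \omega_{\rm c}(\vec\sigma_1\cdot\vec\sigma_3)=\tfrac{27}{32}.
\]

\subsection{Statement of results for the electron gas}
Fix a trap $V$ and an interaction $w$ such that
\begin{itemize}
\item $V\in C^1[-1,1]$ is real, $V(0)=0$, $V'(0)>0$ and $V>0$ on $(0,1]$;
\item $w:\Z\to[0,\infty)$ is even and finitely supported, and $U\equiv w(0)>0$.
\end{itemize}
Put $\Lambda=[-L,L]\cap\Z$ and $W(y)=V(y/L)$. On the Fock space $\mathcal F$ of spin-$\frac12$ fermions in $\Lambda$ consider
\begin{equation}\label{H}
H=\sum_i\big(-\Delta_i+W(x_i)\big)+\sum_{i<j}w(x_i-x_j),
\end{equation}
where $\Delta f(y)=f(y+1)-2f(y)+f(y-1)$ with Dirichlet boundary conditions. The chemical potential is part of $V$, so the right edge of the gas lies at the origin. The choice $w=U\delta_0$ gives the Hubbard chain.

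Let $E_0$ be the lowest eigenvalue of $H$ on $\mathcal F$, and let $\Psi$ be any normalized eigenvector for $E_0$ with a definite number $N$ of electrons. We label the electrons from the right, $x_1\ge x_2\ge\ldots\ge x_N$. At an ordered configuration $X$ the wave function is a vector $\psi(X)\in(\C^2)^{\otimes N}$, whose $k$-th factor is the spin of the $k$-th electron (the normalization is given in Section \ref{sec:ord}). For a function $\varphi$ and $B\in\Ag_m$ we write
\[
\langle\varphi B\rangle=\sum_X\varphi(X)\big\langle\psi(X),B\psi(X)\big\rangle,\qquad \eps=\big(V'(0)/L\big)^{1/3}.
\]
Our main result is the following.

\begin{theo}\label{thm:edge}
For every $m\ge1$, every bounded continuous $\varphi:\R^m\to\C$ and every $B\in\Ag_m$,
\[
\lim_{L\to\infty}\big\langle\varphi(\eps x_1,\ldots,\eps x_m)\,B\big\rangle=\E\big[\varphi(a_1,\ldots,a_m)\big]\,\omega_{\rm c}(B).
\]
\end{theo}

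The limit depends on neither $V$ nor $w$. The interaction need not be weak or integrable, and nothing is assumed about the phase of the gas away from the edge. Combining Theorem \ref{thm:edge} with \eqref{efp} produces a new distribution function.

\begin{cor}\label{cor:up}
Let $x^\uparrow$ be the position of the rightmost electron with spin up. Then $\textnormal{Prob}(\eps x^\uparrow\le x)\to F_\uparrow(x)$ for every $x\in\R$, where
\begin{equation}\label{Fup}
F_\uparrow(x)=\E\Big[2^{-\mathcal N(x)^2}\Big]=\frac1{\sqrt{4\pi\ln2}}\int_{-\infty}^\infty e^{-\frac{\theta^2}{4\ln2}}\det\big(I-(1-e^{\im\theta})K_{\Ai}\big)\Big|_{L^2(x,\infty)}\,\d\theta .
\end{equation}
\end{cor}

\begin{rem}
Without interaction the limit law of $x^\uparrow$ is $F(x;1)$. Independent fair spins on the Airy points would give $F(x;\frac12)$. Formula \eqref{Fup} differs from both, for every $U>0$. Our results concern zero temperature, zero magnetic field and fixed chemical potential. We do not obtain a rate of convergence.
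\end{rem}

\subsection{Further applications and outline of paper}
Let $K,E$ be the complete elliptic integrals of modulus $\km\in(0,1)$, and $K',E'$ those of modulus $\sqrt{1-\km^2}$.

\begin{theo}\label{thm:tail}
As $x\to-\infty$,
\[
\ln F_\uparrow(x)=-\left(\frac{1-\km_*^2}{1+\km_*^2}\right)^2\frac{|x|^3}{12}+o\big(|x|^3\big),
\]
where $\km_*\approx0.576$ is the unique root in $(0,1)$ of
\begin{equation}\label{kstar}
(1+\km^2)E'-2\km^2K'=\frac{2\ln2}\pi\Big[(1+\km^2)E-(1-\km^2)K\Big].
\end{equation}
\end{theo}

Thus the Tracy-Widom constant $\frac1{12}$ is multiplied by approximately $0.251$. The number $\km_*$ is the modulus of the elliptic asymptotics in \cite{B}, at the point of the transition region which dominates \eqref{Fup}.

The proofs proceed as follows.
\begin{enumerate}
\item In Section \ref{sec:corner} we express the time evolution generated by $\D$ through a monodromy matrix. Positivity of the energy then leads to a Riemann-Hilbert problem with a rational solution. That the boost shifts the spectral parameter is classical \cite{Su,Te,Th}. Our argument is a zero temperature relative of the vertex operator method \cite{FR,JM}, and the product form of the extremal level one correlators in that theory suggests \eqref{efp}. We do not use vertex operators.
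\item Section \ref{sec:pre} bounds the probability that electrons collide near the edge, and identifies the wave function at a collision. The tools are Agmon weights \cite{Ag} and Schr\"odinger inequalities for correlation functions \cite{HO}.
\item Section \ref{sec:spin} shows that every limit of the spin state satisfies \eqref{gs}. The coefficient $k$ in \eqref{corner} comes from a balance of forces: collisions with the $(k+1)$-st electron have to support the first $k$ electrons against the trap.
\item Section \ref{sec:charge} treats the positions and proves Theorem \ref{thm:edge} and Corollary \ref{cor:up}. Theorem \ref{thm:tail} is proved in Section \ref{sec:tail}, the only place where \cite{B} is used.
\end{enumerate}

\section{The corner Hamiltonian -- proof of Theorem \ref{thm:corner}}\label{sec:corner}

Put $\D_\ell=\sum_{k<\ell}kP_k$. Any weak limit point of ground states of the matrices $\D_\ell$ satisfies \eqref{gs}, so ground states exist. Throughout this section $\omega$ is an arbitrary ground state. We let $\Omega$ be the cyclic vector of its GNS representation and omit the representation from the notation.

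\subsection{Time evolution}
\begin{lem}\label{lem:dyn}
For all $A\in\Ag$ and $s\in\R$ the norm limit $\alpha_s(A)=\lim_\ell e^{\im s\D_\ell}Ae^{-\im s\D_\ell}$ exists. If $J_\ell(s)$ is real and continuous with $|J_\ell|\le\ell$, then the solution of
\begin{equation}\label{Jeq}
Y'(s)=\im\big[\D_\ell+J_\ell(s)P_\ell,Y(s)\big],\qquad Y(0)=A,
\end{equation}
also converges to $\alpha_s(A)$ as $\ell\to\infty$. Moreover $\alpha_s(A)\Omega=e^{\im s\widehat\D}A\Omega$ with a self-adjoint operator $\widehat\D\ge0$.
\end{lem}

\begin{proof}
We start with a Lieb-Robinson estimate \cite{LR}. For $A\in\Ag_m$ and $\ell\ge m$ put $A^\ell(s)=e^{\im s\D_\ell}Ae^{-\im s\D_\ell}\in\Ag_\ell$ and $c_\ell(s)=\|[P_\ell,A^\ell(s)]\|$. Duhamel's formula gives
\[
\|A^{\ell+1}(s)-A^\ell(s)\|\le\ell\Big|\int_0^sc_\ell\Big|.
\]
Since $P_{\ell+1}$ commutes with $A^\ell$, it follows that $c_{\ell+1}(s)\le2\ell|\int_0^sc_\ell|$, and hence
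\begin{equation}\label{LRb}
c_\ell(s)\le2\|A\|\binom{\ell-1}{m-1}(2|s|)^{\ell-m}.
\end{equation}
For $|s|\le\frac14$ this is exponentially small in $\ell$, so $A^\ell(s)$ converges. By the same formula the propagator of \eqref{Jeq} over any time interval of length $s\le\frac14$ has the same limit on $A$. All these maps are isometries of $\Ag$. They therefore converge on every $A\in\Ag$, and so do their finite compositions. This proves the first two claims for all $s$.

Inserting $A=1+\lambda B$, $\lambda\in\C$, in \eqref{gs} shows that $\omega([\D,B])=0$ for local $B$. Thus $A\Omega\mapsto[\D,A]\Omega$ is a well defined, symmetric and nonnegative operator on local vectors. Let $\widehat\D$ be its Friedrichs extension. Then
\[
\frac{\d}{\d s}A^\ell(s)\Omega=\im\widehat\D A^\ell(s)\Omega-\im\ell\,[P_\ell,A^\ell(s)]\Omega .
\]
Together with \eqref{LRb} this gives the last claim for $|s|\le\frac14$. The general case follows by continuity in $A$ and composition.
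\end{proof}

\subsection{The monodromy matrix}
Introduce an auxiliary spin, labeled $0$. With $P_{0k}$ the transposition of the spins $0$ and $k$, set
\[
R_k=z+P_{0k},\qquad T_\ell=R_\ell\cdots R_1,\qquad \vec Y_\ell(z)=T_\ell\,\vec\sigma_0\,T_\ell^{-1}.
\]
For $z\in\im\R$ each $R_k$ is a multiple of a unitary.

\begin{lem}\label{lem:mono}
Identify the auxiliary spin with the site $\ell+1$. Then $\vec Y_\ell(\im s)\to\alpha_s(\vec\sigma_1)$ in norm as $\ell\to\infty$, for every $s\in\R$.
\end{lem}

\begin{proof}
A computation in the symmetric group $S_3$ gives Sutherland's relation $[P_k,R_{k+1}R_k]=R_{k+1}-R_k$. Let $T^{(k)}$ be $T_\ell$ with the factor $R_k$ omitted. Then $[P_k,T_\ell]=T^{(k)}-T^{(k+1)}$, and summation by parts yields
\[
\partial_zT_\ell=[\D_\ell,T_\ell]+\ell R_\ell^{-1}T_\ell .
\]
As $\D_\ell$ commutes with $\vec\sigma_0$, we obtain $\partial_z\vec Y_\ell=[\D_\ell+\ell R_\ell^{-1},\vec Y_\ell]$. Since $R_\ell^{-1}=(P_{0\ell}-z)/(1-z^2)$, this is \eqref{Jeq} with $J_\ell(s)=\ell/(1+s^2)$. Finally $\vec Y_\ell(0)=\vec\sigma_1$.
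\end{proof}

We next solve for $\vec\sigma_0$ in terms of $\vec Y_n$. Let $M_k$ be the $3\times3$ matrix with operator entries which acts by $M_k\vec y=\im\,\vec\sigma_k\times\vec y$. The Pauli relations give
\[
M_k^2+M_k=2,\qquad M_k\vec\sigma_k=-2\vec\sigma_k,\qquad \vec\sigma_k\cdot M_k\vec y=-2\,\vec\sigma_k\cdot\vec y,\qquad[\vec\sigma_0,P_{0k}]=M_k\vec\sigma_0 .
\]
Consequently
\begin{equation}\label{Lax}
R_k\vec\sigma_0R_k^{-1}=\frac{\vec\sigma_k}{1-z^2}+\mathcal L_k\vec\sigma_0,\qquad \mathcal L_k=\frac{z(M_k-z)}{1-z^2},\qquad \mathcal L_k^{-1}=\frac{(1+z)(M_k+1+z)}{z(z+2)} .
\end{equation}
Iteration gives $\vec Y_n=\mathcal L_1\cdots\mathcal L_n\vec\sigma_0+(1-z^2)^{-1}\sum_{k=1}^n\mathcal L_1\cdots\mathcal L_{k-1}\vec\sigma_k$, that is,
\begin{equation}\label{inv}
\vec\sigma_0=\mathcal L_n^{-1}\cdots\mathcal L_1^{-1}\vec Y_n(z)+\vec Z_n(z),\qquad \vec Z_n(z)=\frac1{z(z+2)}\sum_{k=1}^n\mathcal L_n^{-1}\cdots\mathcal L_{k+1}^{-1}\vec\sigma_k .
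\end{equation}
The components $Z_n^\mu$ of $\vec Z_n$ are rational functions with values in $\Ag_n$.

\subsection{The Riemann-Hilbert problem}
Fix $n\ge0$, a self-adjoint $B\in\Ag_n$ and $\mu\in\{1,2,3\}$.

\begin{problem}\label{RHP}
Determine a scalar function $g(z)$ such that
\begin{itemize}
\item $g$ is analytic in $\C\setminus(\im\R\cup\{\pm2\})$, has poles of order at most $n$ at $\pm2$, and satisfies $g(-\bar z)=\overline{g(z)}$;
\item $g$ extends continuously across $\im\R$;
\item $g(z)=\omega\big(BZ_n^\mu(z)\big)+\mathcal O\big((z+1)^n\big)$ as $z\to-1$;
\item $g(z)\to0$ as $z\to\infty$.
\end{itemize}
\end{problem}

A solution is a polynomial of degree less than $2n$ divided by $(4-z^2)^n$. Its first $n$ Taylor coefficients at each of $z=\pm1$ are prescribed. By Hermite interpolation it is unique, and it depends only on the restriction of $\omega$ to $\Ag_n$.

\begin{prop}\label{prop:rec}
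If $g$ solves Problem \ref{RHP}, then $\omega(B\sigma^\mu_{n+1})=g(0)$.
\end{prop}

\begin{proof}
For $z\in\im\R$ let $\mathcal U=R_\ell\cdots R_{n+1}$, with the auxiliary spin again placed at the site $\ell+1$. Choose a limit point $\varrho_z$, as $\ell\to\infty$, of the states $A\mapsto\omega(\mathcal UA\,\mathcal U^{-1})$ on the algebra of the spins $0,1,\ldots,n$. The operator $\mathcal U$ commutes with $\Ag_n$, and $\mathcal U\vec Y_n\mathcal U^{-1}=\vec Y_\ell$. Lemmas \ref{lem:dyn} and \ref{lem:mono} therefore give, for $A\in\Ag_n$,
\begin{equation}\label{half}
\varrho_z(A)=\omega(A),\qquad\varrho_z\big(A\vec Y_n(z)\big)=\big\langle A^*\Omega,e^{z\widehat\D}\vec\sigma_1\Omega\big\rangle .
\end{equation}
The last expression is bounded and continuous for $\Re z\le0$, and analytic for $\Re z<0$.

Define $g(z)=\varrho_z(B\sigma_0^\mu)$ for $z\in\im\R$. This function is real and bounded. We have $R_{n+1}\vec\sigma_0R_{n+1}^{-1}=\vec\sigma_{n+1}+\mathcal O(z)$, and the other factors of $\mathcal U$ commute with $\vec\sigma_{n+1}$. Hence $g(z)\to\omega(B\sigma^\mu_{n+1})$ as $z\to0$.

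Now insert \eqref{inv} and use \eqref{half}. By the form of $\mathcal L_k^{-1}$ in \eqref{Lax}, the function $g$ continues to $\Re z<0$. Its only singularity there is a pole of order at most $n$ at $-2$. It is bounded at infinity and is $\mathcal O(|z|^{-n})$ at the origin. The first term of \eqref{inv} contains the factor $(1+z)^n$, which gives the required behavior at $-1$. Since $g$ is real on $\im\R$, Schwarz reflection continues it to $\Re z>0$. The singularity at $0$ is at worst a pole, and it is removable because $g$ is bounded on $\im\R$. Thus $g$ is rational and has the first three properties of Problem \ref{RHP}. Letting $z\to-\infty$, where $\mathcal L_k^{-1}\to1$ and $\vec Z_n\to0$, we find
\[
g(\infty)=\langle B\Omega,Q_0\sigma_1^\mu\Omega\rangle,\qquad Q_0=\text{projection onto }\ker\widehat\D .
\]

It remains to show that $c\equiv\sum_\mu\|Q_0\sigma_1^\mu\Omega\|^2$ vanishes. Take $n=1$ and put
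\[
q(z)=\varrho_z(\vec\sigma_1\cdot\vec\sigma_0),\qquad G(z)=\sum_\mu\big\langle\sigma_1^\mu\Omega,e^{z\widehat\D}\sigma_1^\mu\Omega\big\rangle .
\]
By \eqref{Lax} and \eqref{half}, $(1-z^2)G(z)=3-z(z+2)q(z)$, so that $q(-1)=-3$. By what we have proved, $q$ is rational with at most simple poles at $\pm2$, and $q(1)=-3$, $q(\infty)=c$. Hence
\[
q(z)=\frac{-9+c(1-z^2)}{4-z^2},\qquad G(z)-c=\frac1{2-z}\left(\frac6{1-z}-2c\right).
\]
The spectral theorem gives $G(z)\ge c$ for all $z<0$. Letting $z\to-\infty$ forces $c=0$.
\end{proof}

\subsection{Extraction of the correlation functions}
By Proposition \ref{prop:rec} the restriction of $\omega$ to $\Ag_n$ determines its restriction to $\Ag_{n+1}$. So the ground state is unique, and in particular invariant under rotations of all spins.

Let $B_n=\prod_{k\le n}\frac12(1+\sigma_k^3)$ and $p_n=\omega(B_n)$. The operator $Z_n^3$ commutes with $\sum_{k\le n}\sigma^3_k$. Therefore $B_nZ_n^3=\zeta_nB_n$, where $\zeta_n$ is the expectation of $Z_n^3$ in the vector with all spins up. In that vector the expectation of $\vec\sigma_k$ is $\vec e_3$, and the expectation of $M_k$ annihilates $\vec e_3$. With $\lambda=(1+z)^2/(z(z+2))$ we obtain
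\[
\zeta_n=\frac{1+\lambda+\ldots+\lambda^{n-1}}{z(z+2)}=\lambda^n-1 .
\]
For $B=B_n$ and $\mu=3$, the function $p_n+g$ thus vanishes to order $n$ at $z=\pm1$ and tends to $p_n$ at infinity. Hence
\[
p_n+g(z)=p_n\left(\frac{1-z^2}{4-z^2}\right)^n .
\]
At $z=0$ this reads $2p_{n+1}=4^{-n}p_n$. As $p_0=1$, we conclude that $p_n=2^{-n^2}$, and Theorem \ref{thm:corner} is proved.

\section{Preliminary steps for the electron gas}\label{sec:pre}

From now on $L$ is large, and constants $C,c$ do not depend on $L$ or $\Psi$. We write $y_-=\max(-y,0)$ and fix an integer $\rho\ge1$ with $w(r)=0$ for $|r|>\rho$. The assumptions on $V$ give
\begin{equation}\label{Wb}
|W(y+1)-W(y)|\le C\eps^3,\qquad W(y)\ge c\eps^3y\ \ (y\ge0),\qquad W(y)\ge-C\eps^3y_- .
\end{equation}
Also $W(y+1)-W(y)=\eps^3(1+o(1))$ uniformly for bounded $\eps y$.

\subsection{The ordered representation}\label{sec:ord}
A configuration is a sequence $X=(x_1\ge\ldots\ge x_N)$ in $\Lambda$ which takes each value at most twice. Its gaps are $r_j=x_j-x_{j+1}$. Let $\Pi^s_j=\frac12(1-P_j)$ and $\Pi^t_j=\frac12(1+P_j)$ be the singlet and triplet projections, and put $\Pi_X=\prod_{j:\,r_j=0}\Pi^s_j$. If $X$ has $d(X)$ doubly occupied sites, we set
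\[
\psi(X)=\sqrt{N!}\,2^{-d(X)/2}\,\Psi(x_1,\ldots,x_N).
\]
This identifies $\mathcal F$ unitarily with $\bigoplus_X\operatorname{ran}\Pi_X$. Antisymmetry turns \eqref{H} into
\begin{equation}\label{Hord}
(H\Phi)(X)=\Big[\sum_i\big(2+W(x_i)\big)+\sum_{i<j}w(x_i-x_j)\Big]\Phi(X)-\sum_{Y\sim X}t_{XY}\,\Pi_X\Phi(Y).
\end{equation}
Here $Y\sim X$ means that $Y$ arises from $X$ by a \emph{hop}, a change of one coordinate by $\pm1$. The amplitude is $t_{XY}=\sqrt{nn'}\le2$, where $n$ is the occupation of the departure site in $X$ and $n'$ that of the arrival site in $Y$. For a real function $G$ of the configuration we have the localization formula
\begin{equation}\label{IMS}
\Re\langle G^2\Phi,H\Phi\rangle=\langle G\Phi,HG\Phi\rangle-\frac12\sum_X\sum_{Y\sim X}t_{XY}\big(G(X)-G(Y)\big)^2\,\Re\langle\Phi(X),\Phi(Y)\rangle .
\end{equation}

We also use the amplitudes $\Psi_n(y)=c_{y_n}\cdots c_{y_1}\Psi\in(\C^2)^{\otimes n}\otimes\mathcal F$ for $y\in\Lambda^n$, where $c_y=(c_{y\uparrow},c_{y\downarrow})$ are the annihilation operators. They are extended by zero outside $\Lambda^n$. With $\hat n_z$ the occupation of the site $z$, the eigenvalue equation reads
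\begin{equation}\label{amp}
\Big[\sum_{i=1}^n\big(-\Delta_i+W(y_i)\big)+\sum_{i<j}w(y_i-y_j)+(H-E_0)+\mathcal W(y)\Big]\Psi_n(y)=0 ,
\end{equation}
where $\mathcal W(y)=\sum_{i,z}w(y_i-z)\hat n_z$. The operators $H-E_0$ and $\mathcal W(y)$ act on $\mathcal F$ and are nonnegative.

\subsection{Tightness}
\begin{lem}\label{lem:left}
We have $N\to\infty$, and $\langle e^{2\kappa\eps(x_m)_-}\rangle\le C$ for all fixed $m$ and $\kappa$.
\end{lem}

\begin{proof}
Put $x_m=-L-1$ in configurations with fewer than $m$ electrons. We claim that for large fixed $S$ and all $\Phi$ supported in $\{x_m\le-S/\eps\}$,
\begin{equation}\label{coerc}
\langle\Phi,(H-E_0)\Phi\rangle\ge(S/4-C_m)\,\eps^2\|\Phi\|^2 .
\end{equation}
Choose $m$ intervals $J_a\subset\{-S+2\le\eps y\le-S/2\}$ of $\lfloor1/\eps\rfloor$ sites each, at mutual distance at least $3/\eps$. Let
\[
\theta_a(X)=\min\big\{1,\eps\,(\operatorname{dist}(X,J_a)-\rho)_+\big\}.
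\]
On the support of $\Phi$ these functions depend only on $x_1,\ldots,x_{m-1}$, and at least one of them equals $1$. Put $\chi_a=\theta_a(\sum_b\theta_b^2)^{-1/2}$. By \eqref{IMS},
\[
\langle\Phi,(H-E_0)\Phi\rangle\ge\sum_a\langle\chi_a\Phi,(H-E_0)\chi_a\Phi\rangle-C_m\eps^2\|\Phi\|^2 .
\]
In the state $\chi_a\Phi$ no electron lies within distance $\rho$ of $J_a$. Add an electron in the lowest Dirichlet mode $f$ of $J_a$. This preserves the norm and changes the energy per unit norm by $\langle f,(-\Delta+W)f\rangle\le(C-S/4)\eps^2$. The new energy is at least $E_0$, and \eqref{coerc} follows.

Applied to $\psi$ itself, \eqref{coerc} excludes $N<m$. Now let $G=e^{\kappa\eps(x_m)_-}$ and $\widetilde G=(G-e^{\kappa S})_+$. At most two hops change $x_m$. So \eqref{IMS}, \eqref{coerc} and $(H-E_0)\psi=0$ give $(S/4-C_m)\|\widetilde G\psi\|^2\le C_\kappa\|G\psi\|^2$. Since $\|G\psi\|\le\|\widetilde G\psi\|+e^{\kappa S}$, it suffices to take $S$ large.
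\end{proof}

\begin{lem}\label{lem:right}
Every moment of $\sum_ie^{2\eps x_i}$ is bounded, and
\begin{equation}\label{kin}
\sum_ye^{2\eps y}\|\Psi_1(y+1)-\Psi_1(y)\|^2\le C\eps^2 .
\end{equation}
\end{lem}

\begin{proof}
For $b\in(0,\infty)^n$ let $\chi(y)=e^{\eps b\cdot y}$ and $T(b)=\sum_y\chi^2\|\Psi_n\|^2$, with $T=1$ for $n=0$. Pair \eqref{amp} with $\chi^2\Psi_n$, drop the nonnegative terms and commute $\chi$ through the Laplacians. This gives
\begin{equation}\label{cacc}
\sum_{i=1}^n\big\langle\chi\Psi_n,(-\Delta_i+W(y_i)-C_1\eps^2)\chi\Psi_n\big\rangle\le0 .
\end{equation}

Consider the one-particle operator
\[
Q=e^{\eps b_iy}\big(-\tfrac12\Delta+W-(C_1+1)\eps^2\big)e^{\eps b_iy}.
\]
Cut $\Lambda$ into blocks of length of order $1/\eps$ and delete the gradient terms between blocks. By \eqref{Wb} the blocks to the right of $C/\eps$ contribute nonnegatively. On the block near $-j/\eps$ at most $C(1+|j|)$ Neumann modes can contribute negatively, each by at most $C(1+|j|)e^{-2b_ij}\eps^2$. Thus $Q\ge-Q'$ with $Q'\ge0$ and $\operatorname{tr}Q'\le C\eps^2$.

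By the Pauli principle, the second quantization of $Q$ is at least $-2\operatorname{tr}Q'$. We apply this in the variable $y_i$, with the other variables fixed. Let $b^{(i)}$ be $b$ without its $i$-th entry. Then \eqref{cacc} implies
\[
\sum_i\Big[\tfrac12\|\nabla_i(\chi\Psi_n)\|^2+\eps^2T(b)\Big]\le C\eps^2\sum_iT(b^{(i)}).
\]
By induction on $n$ all $T(b)$ are bounded. The moments in question are finite sums of such quantities, and the case $n=1$ gives \eqref{kin}.
\end{proof}

\subsection{Collision estimates}
\begin{lem}\label{lem:coll}
Let $n\ge2$, $\kappa\ge0$, and let $G=e^{\kappa\eps(x_1)_-}$ act on the factor $\mathcal F$. There is a constant $C_0$, independent of $\kappa$, such that for all $y\in\Lambda^n$ and $i\ne j$,
\[
\|G\Psi_n(y)\|\le C\eps^{\frac n2+1}\big(1+|y_i-y_j|\big)\prod_{l=1}^ne^{-\eps y_l+C_0\eps(y_l)_-}.
\]
\end{lem}

\begin{proof}
By symmetry take $(i,j)=(1,2)$ and write $r(y)=y_1-y_2$. Let $\phi=\|G\Psi_n\|$ and $\chi=e^{\eps\sum y_l}$. By Lemmas \ref{lem:left} and \ref{lem:right} and the Cauchy-Schwarz inequality,
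\[
\sum_y\chi^2\phi^2\le\Big\langle\Big(\sum_ie^{2\eps x_i}\Big)^ne^{2\kappa\eps(x_{n+1})_-}\Big\rangle\le C .
\]
Pair \eqref{amp} at the point $y$ with $G^2\Psi_n(y)$ and use \eqref{IMS}. We get
\[
\Big(-\Delta+\sum_lW(y_l)+U\delta_{r(y),0}-C\eps^2\Big)\phi\le0\qquad\text{on }\Lambda^n .
\]

Let $Y_s$ be the random walk on $\Z^n$ with generator $\Delta$, started at $y$. Let $\ell_s$ be the time it has spent in $\{r=0\}$ up to time $s$. Put $T=\eps^{-2}$ and $M=\eps\max_{s\le T}|Y_s-y|$. All exponential moments of $M$ are bounded. The Feynman-Kac formula and \eqref{Wb} give
\begin{equation}\label{FK}
\phi(y)\le Ce^{\frac12C_0\eps\sum(y_l)_-}\,\E\big[e^{CM-U\ell_T}\phi(Y_T)\big].
\end{equation}
Since $\textnormal{Prob}(Y_T=z)\le C\eps^n$, the Cauchy-Schwarz inequality yields
\[
\phi(y)\le C\eps^{n/2}\chi(y)^{-1}e^{\frac12C_0\eps\sum(y_l)_-}.
\]
Inserting this back into \eqref{FK}, we are left to prove that
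\[
\E\big[e^{CM-U\ell_T}\big]\le C\eps(1+|r(y)|).
\]

We may assume $|r(y)|\le1/\eps$. Let $\tau$ be the first time at which $|Y_s-y|\ge1/\eps$ or $s=T$. By the strong Markov property it suffices to bound $\E[e^{-U\ell_\tau}]$. Put
\[
\beta(s,z)=\frac{2n+1}4\Big[3\eps\big(|r(z)|+4/U\big)-\eps^2r(z)^2\Big]+\eps^2|z-y|^2+\eps^2s .
\]
The function $|r|+4/U$ is annihilated by $\Delta-U\delta_{r,0}$. Hence $(\partial_s+\Delta-U\delta_{r,0})\beta\le0$. Up to time $\tau$ we have $|r|\le3/\eps$, so $\beta(\tau,Y_\tau)\ge1$. Optional stopping gives $\E[e^{-U\ell_\tau}]\le\beta(0,y)$, as required.
\end{proof}

If the first $n$ electrons are at $y_1\ge\ldots\ge y_n$, then $G\ge e^{\kappa\eps(y_n)_-}$ on the remaining ones. Taking $\kappa$ large we find, for every $j<n$,
\begin{equation}\label{joint}
\textnormal{Prob}(x_1=y_1,\ldots,x_n=y_n)\le C\eps^{n+2}(1+y_j-y_{j+1})^2\,e^{-2\eps\sum_l|y_l|}.
\end{equation}
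In particular, for fixed $R$ and $i\neq j$,
\begin{equation}\label{rare}
\textnormal{Prob}(r_j\le R)=\mathcal O(\eps^3),\qquad\textnormal{Prob}(r_i\le R,\ r_j\le R)=\mathcal O(\eps^4).
\end{equation}

\subsection{The local model near a collision}
Let $f_e$ and $f_o$ be the even and the odd solution of $-2\Delta f+wf=0$ on $\Z$, normalized by
\[
f_e(r)=r-a_e,\qquad f_o(r)=r-a_o,\qquad r\ge\rho .
\]
Since $w\ge0$ and $U>0$, this normalization is possible, $f_e$ is comparable to $1+|r|$, and $f_o>0$ for $r\ge1$. Constancy of the Wronskian gives
\begin{equation}\label{AF}
a_o-a_e=f_e(0)f_o(1)>0 .
\end{equation}
We define
\[
\ff_j(r)=f_e(r)\Pi^s_j+f_o(r)\Pi^t_j,\qquad\mathsf a_j=a_e\Pi^s_j+a_o\Pi^t_j,
\]
so that $\ff_j(r)=r-\mathsf a_j$ for $r\ge\rho$. A hat on a function of $r\ge0$ means that its value at $r=0$ is multiplied by $2^{-1/2}$. For a configuration with $r_j=1$ we put $\xi_j(X)=\ff_j(1)^{-1}\psi(X)$.

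\begin{lem}\label{lem:model}
Fix $j<n$ and $d\in\Z^n$ with $r\equiv1+d_j-d_{j+1}\ge0$, and let $X+d$ denote $X$ with its first $n$ coordinates displaced by $d$. Then
\[
\sum_X\big\|\psi(X+d)-\widehat\ff_j(r)\xi_j(X)\big\|^2=o(\eps^3).
\]
The sum is over all $X$ with $r_j=1$ in which the other gaps among $r_1,\ldots,r_n$ exceed $2|d|_\infty$.
\end{lem}

\begin{proof}
Let $y=(x_1,\ldots,x_n)$. By \eqref{joint} we may restrict the sum to $|\eps y|\le S$ with $S$ large and fixed, and to $y$ whose other gaps exceed an arbitrarily large fixed number. There are $\mathcal O(\eps^{1-n})$ such $y$. The vectors $\psi(X+d)$ are components of $\Psi_n(y+d)$, up to the factor $2^{-1/2}$ when $r=0$. It is therefore enough to show that
\begin{equation}\label{vlim}
v(d)-\ff_j(r)\ff_j(1)^{-1}v(0)\to0,\qquad v(d)\equiv\eps^{-\frac n2-1}\Psi_n(y+d),
\end{equation}
along every sequence of such $y$ whose other gaps tend to infinity. We now let $d$ range over all of $\Z^n$, with $r=1+d_j-d_{j+1}\in\Z$.

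Lemma \ref{lem:coll} gives $\limsup\|v(d)\|\le C(1+|r|)$. The operator $\mathcal W$ is bounded, and it vanishes unless a further electron is within distance $\rho$ of one of the first $n$. Lemma \ref{lem:coll} for $n+1$ thus gives $\mathcal Wv(d)=\mathcal O(\eps^{1/2})$. By \eqref{amp},
\[
\big(-\Delta+w(r)+H-E_0\big)v(d)\to0\qquad\text{for every }d .
\]
Let $Q_\theta$ be the spectral projection of $H-E_0$ onto $(\theta,\infty)$, where $\theta>0$. The function $h(d)=\limsup\|Q_\theta v(d)\|$ grows at most linearly and satisfies $(2n+\theta)h(d)\le\sum_{d'\sim d}h(d')$. Iterating this inequality shows that $h=0$. Applying $1-Q_\theta$ to the equation and letting $\theta\downarrow0$, we obtain $(-\Delta+w(r))v(d)\to0$.

Pair $v$ with a sequence of unit vectors in the range of $\Pi_j^s$, or of $\Pi_j^t$, and pass to a subsequence. The limit is a scalar solution $g$ of $(-\Delta+w(r))g=0$ with $|g|\le C(1+|r|)$. We claim that $g$ depends only on $r$, and use the argument of Choquet and Deny. We may take $g$ real. The function $q=g/f_e(r)$ is bounded, and it is harmonic for the nearest neighbor walk which steps to $d'$ with probability proportional to $f_e(r(d'))$. These probabilities are bounded below and invariant under every translation $e$ that preserves $r$. So $q(\cdot+e)-q$ is bounded and harmonic. Suppose its supremum were positive. It would then stay close to the supremum at $d,d+e,\ldots,d+ke$, for any $k$ and a suitable $d$. This contradicts the boundedness of $q$. The same holds for $-q$, which proves the claim.

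By antisymmetry $g$ is even in $r$ in the singlet case and odd in the triplet case. It is therefore a multiple of $f_e$, respectively $f_o$. As the unit vectors were arbitrary, \eqref{vlim} follows.
\end{proof}

\section{The limit of the spins}\label{sec:spin}

By \eqref{rare} the positive functionals
\[
B\mapsto\eps^{-3}\sum_{X:\,r_j=1}\langle\xi_j(X),B\xi_j(X)\rangle
\]
are bounded. Pass to a subsequence along which they converge to $\mathcal C_j(B)$ and $\langle B\rangle\to\omega(B)$, for all $j$ and all local $B$.

\begin{prop}\label{prop:spin}
We have $\mathcal C_k=\frac k2\,\omega$ for every $k\ge1$, and $\omega$ is a ground state of $\D$. Hence $\langle B\rangle\to\omega_{\rm c}(B)$ as $L\to\infty$.
\end{prop}

The proof occupies the rest of this section.

\subsection{The trial vector}
Fix $B\in\Ag_m$, an integer $k$ with $0\le k\le m$, and an integer $R>\rho+2$. Put $n=m+2$. Let $e^{(k)}$ be the displacement of the first $k$ electrons by one site to the right. We define $\Phi=\mathcal T\psi$ as follows.
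\begin{itemize}
\item If $r_1,\ldots,r_m\ge R$, then $\Phi(X)=B\psi(X+e^{(k)})$.
\item If $r_j<R$ for some $j\le m$, while all other gaps among $r_1,\ldots,r_{m+1}$ are at least $R$, then
\[
\Phi(X)=\widehat\ff_j(r_j)\,\ff_j(R)^{-1}B\,\psi\big(X+(R-r_j)e^{(j)}+e^{(k)}\big).
\]
\item Otherwise $\Phi(X)=0$.
\end{itemize}
Since $\ff_j(0)$ is a multiple of $\Pi_j^s$, we have $\Phi(X)\in\operatorname{ran}\Pi_X$. So $\Phi\in\mathcal F$, and
\begin{equation}\label{two}
\langle\psi,(H-E_0)\Phi\rangle=0,\qquad\langle\Phi,(H-E_0)\Phi\rangle\ge0 .
\end{equation}

Write $H=H'+H''$. Here $H'$ contains the hops of $x_1,\ldots,x_n$ and the diagonal terms of \eqref{Hord} that involve one of $x_1,\ldots,x_m$. The map $\mathcal T$ moves only the first $m$ electrons, its coefficients depend only on $x_1,\ldots,x_n$, and it acts only on the first $m+1$ spins. A hop in $H''$ has an amplitude independent of $x_1,\ldots,x_m$, and it can create a singlet projection $\Pi^s_i$ only for $i\ge n$. Hence $H''$ commutes with $\mathcal T$, and
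\begin{equation}\label{comm}
(H-E_0)\Phi=[H',\mathcal T]\psi .
\end{equation}
The coefficients of $H'$ are bounded uniformly in $L$. Thus $\Phi(X)$ and $((H-E_0)\Phi)(X)$ are bounded by $C\sum_d\|\psi(X+d)\|$, where $d$ runs over a fixed finite subset of $\Z^n$.

\subsection{Evaluation of the two forms}
We split the sums over $X$ in \eqref{two} into three parts. By \eqref{joint}, configurations in which one of $x_1,\ldots,x_n$ is within bounded distance of $\pm L$ contribute $\mathcal O(\eps^\infty)$, and we ignore them.

\smallskip
\noindent(A) \emph{No collision: $r_1,\ldots,r_m>R$.} The equation for $\psi$ at $X+e^{(k)}$ gives
\[
((H-E_0)\Phi)(X)=-\sum_{i\le k}\big(W(x_i+1)-W(x_i)\big)B\psi(X+e^{(k)}).
\]
This vanishes for $k=0$. For general $k$, tightness allows us to restrict to $|\eps x_i|\le S$ for $i\le m$. On that set $\sum_X\|\psi(X+e^{(k)})-\psi(X)\|^2=\mathcal O(\eps^2)$, by \eqref{kin} applied to one electron at a time. So part (A) contributes $-k\eps^3\omega(B)+o(\eps^3)$ to the first form.

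\smallskip
\noindent(B) \emph{Multiple collisions: $r_j\le R$ for some $j\le m$, and another gap among $r_1,\ldots,r_n$ is at most $10R$.} By \eqref{comm} and \eqref{rare}, the contribution to either form is $\mathcal O(\eps^4)$.

\smallskip
\noindent(C) \emph{A single collision: $r_j\le R$ with $j\le m$, and the other gaps exceed $10R$.} Let $\xi=\xi_j(X+(1-r_j)e^{(j)})$ and $\delta=\delta_{jk}$. By Lemma \ref{lem:model}, at all configurations that enter \eqref{comm} we may replace $\psi$ by $\widehat\ff_j(r)\xi$ and $\Phi$ by $\widehat g(r)\xi$. Here $r$ is the $j$-th gap of the configuration and
\[
g(r)=\begin{cases}B\,\ff_j(r+\delta),&r\ge R,\\ \ff_j(r)\ff_j(R)^{-1}B\,\ff_j(R+\delta),&0\le r\le R .\end{cases}
\]
The squares of the errors sum to $o(\eps^3)$, and those of the main terms to $\mathcal O(\eps^3)$. So the replacement changes both forms by $o(\eps^3)$.

By \eqref{Hord}, on such functions $H'$ acts as $\mathfrak h-4+\sum_{i\le m}W(x_i)$, where
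\begin{align*}
(\mathfrak hg)(r)&=(4+w(r))g(r)-2g(r+1)-2g(r-1),\qquad r\ge1,\\
(\mathfrak hg)(0)&=(4+U)g(0)-4\Pi_j^sg(1).
\end{align*}
The terms other than $\mathfrak h$ cancel in the commutator \eqref{comm}, up to a factor $\mathcal O(\eps^3)$. We have $\mathfrak h\ff_j=0$, and hence $(\mathfrak hg)(r)=0$ for $r<R$. Writing $\ff=\ff_j(R)=R-\mathsf a_j$, we compute
\[
(\mathfrak hg)(R)=-2\Big[B(\ff+1+\delta)-(\ff+1)\ff^{-1}B(\ff+\delta)\Big]=2\,\ff^{-1}\big([\mathsf a_j,B]+\delta B\big).
\]
At $r_j=R$ we have $\psi\approx\ff\xi$, and for $k=0$ also $\Phi\approx B\ff\xi$. By \eqref{rare}, the restriction on the other gaps does not affect the limits $\mathcal C_j$.

\subsection{Balance of forces}
Divide \eqref{two} by $\eps^3$ and pass to the limit. For $0\le k\le m$, with $\mathcal C_0=0$, we obtain
\begin{equation}\label{force}
-k\,\omega(B)+2\,\mathcal C_k(B)+2\sum_{j=1}^m\mathcal C_j\big([\mathsf a_j,B]\big)=0 .
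\end{equation}
The second form, for $k=0$, gives
\begin{equation}\label{pos}
\sum_{j=1}^m\mathcal C_j\Big(\ff_j(R)B^*\ff_j(R)^{-1}[\mathsf a_j,B]\Big)\ge0 .
\end{equation}
The case $k=0$ of \eqref{force} shows that the sum in \eqref{force} vanishes. So $\mathcal C_k(B)=\frac k2\omega(B)$ for $k\le m$. As $m$ is arbitrary, $\mathcal C_k=\frac k2\omega$ for all $k$.

Now let $R\to\infty$ in \eqref{pos}. Then $\ff_j(R)B^*\ff_j(R)^{-1}\to B^*$. Also $[\mathsf a_j,B]=\frac12(a_o-a_e)[P_j,B]$. In view of \eqref{AF} we arrive at
\[
\sum_{j=1}^mj\,\omega\big(B^*[P_j,B]\big)\ge0 ,
\]
which is \eqref{gs}. By Theorem \ref{thm:corner} every subsequential limit equals $\omega_{\rm c}$. This proves Proposition \ref{prop:spin}.

\section{The limit of the positions -- proof of Theorem \ref{thm:edge}}\label{sec:charge}

\subsection{Spinless fermions}
Let $S=(\ln\frac1\eps)^{1/2}$ and $J=\Lambda\cap[-S/\eps,\infty)$. Let $\mathcal P(X)$ be the number of pairs $i<j$ with $x_i\in J$ and $x_i-x_j\le\rho$. By Lemma \ref{lem:coll},
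\begin{equation}\label{pairs}
\langle\mathcal P\rangle\le C\eps^3e^{CS}=o(\eps^2).
\end{equation}
Call a configuration \emph{simple} if no site of $J$ is doubly occupied. Let $\mathcal F_s$ be the corresponding subspace and $\psi_s$ the projection of $\psi$ onto it. Then $\|\psi-\psi_s\|\to0$. In the ordered representation,
\[
\mathcal F_s=\bigoplus_k{\textstyle\bigwedge^k}\ell^2(J)\otimes\mathcal M_k,\qquad\mathcal M_k=(\C^2)^{\otimes k}\otimes\mathcal F(\Lambda\setminus J).
\]
We regard $\mathcal F_s$ as a subspace of $\bigwedge\ell^2(J)\otimes\bigoplus_k\mathcal M_k$. Let $b_y$ be the spinless annihilation operators on the first factor. Let $s_\sigma:\mathcal M_k\to\mathcal M_{k+1}$ insert the spin $\sigma$ in the first place. Thus $s_\sigma^*s_\sigma=1$, and $\sum_\sigma s_\sigma s_\sigma^*=1$ on $\mathcal M_k$ for $k\ge1$. For $f\in C_c^\infty(\R)$ put $b(f)=\sum_y\eps^{1/2}\overline{f(\eps y)}\,b_y$.

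The quantity $\|(b_{y+1}-b_y)\psi_s\|^2$ is the expectation in $\psi_s$ of the nonnegative operator
\[
\sum_\sigma(c_{y+1,\sigma}-c_{y\sigma})^*(c_{y+1,\sigma}-c_{y\sigma}).
\]
This operator connects $\mathcal F_s$ with its complement only through configurations with two electrons in $\{y,y+1\}$. So \eqref{kin}, \eqref{pairs} and Lemma \ref{lem:right} give, for every fixed $S_0$,
\begin{equation}\label{kinb}
\sum_{\eps y\ge-S_0}\|b_y\psi_s\|^2\le C,\qquad\sum_{\eps y\ge-S_0}\|(b_{y+1}-b_y)\psi_s\|^2\le C\eps^2 .
\end{equation}

\begin{lem}\label{lem:ineq}
Let $h=-\frac{\d^2}{\d x^2}+x$ and $f\in C_c^\infty(\R)$. As $L\to\infty$,
\[
\Re\big\langle b(f)\psi_s,b(hf)\psi_s\big\rangle\le o(1),\qquad\Re\big\langle b(f)^*\psi_s,b(hf)^*\psi_s\big\rangle\ge-o(1).
\]
\end{lem}

\begin{proof}
Let $A$ be $b(f)s_\sigma^*$ or its adjoint. Both preserve $\mathcal F_s$. Let $H_0$ be the compression of $H$ to $\mathcal F_s$, with the interaction of all pairs counted by $\mathcal P$ removed. It is the sum of three terms: the spinless second quantization of $-\Delta+W$ on $J$, the Hamiltonian of $\Lambda\setminus J$, and the hops across the left endpoint of $J$. The last two commute with $A$. Indeed, these hops do not change the number of electrons to the right of any site in the support of $f(\eps\,\cdot)$, and their singlet projections do not involve the spin that is removed. Consequently
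\begin{equation}\label{cm}
[H_0,b(f)s_\sigma^*]=-\eps^2\,b(hf)s_\sigma^*+o(\eps^2)
\end{equation}
in norm.

The removed interaction is at most $C\mathcal P$. From a configuration $X$ there are at most $2\mathcal P(X)$ hops that connect simple and non-simple configurations. So $(H-E_0)\psi=0$ implies
\[
|\langle\Phi,(H_0-E_0)\psi_s\rangle|\le C\|\mathcal P^{1/2}\Phi\|\,\|\mathcal P^{1/2}\psi\|,\qquad\Phi\in\mathcal F_s .
\]
It follows that
\begin{equation}\label{loc}
0\le\langle A\psi_s,(H-E_0)A\psi_s\rangle\le\Re\langle A\psi_s,[H_0,A]\psi_s\rangle+C\|\mathcal P^{1/2}A\psi_s\|^2+C\|\mathcal P^{1/2}A^*A\psi_s\|\,\|\mathcal P^{1/2}\psi\| .
\end{equation}

The pairs that straddle the endpoint of $J$ are unaffected by $A$. A pair of sites $y,y'\in J$ contributes $\|b_yb_{y'}\Phi\|^2$ to $\|\mathcal P^{1/2}\Phi\|^2$. The operator $b_yb_{y'}$ commutes with $b(f)$, and
\[
[b_yb_{y'},b(f)^*]=\eps^{1/2}\big(f(\eps y')b_y-f(\eps y)b_{y'}\big).
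\]
By \eqref{kinb}, the squared norms of the last operators applied to $\psi_s$, summed over $|y-y'|\le\rho$, are $\mathcal O(\eps^3)$. With \eqref{pairs}, both error terms in \eqref{loc} are therefore $o(\eps^2)$. Insert \eqref{cm} and its adjoint, and in the first case sum over $\sigma$.
\end{proof}

\subsection{Identification of the limit}
Let $B\in\Ag_m$ be nonnegative. We let $B$ act on the first $m$ spins of $\mathcal M_k$ for $k\ge m$, and as zero for $k<m$. Along a subsequence, the expectations in $\psi_s$ of $pB$ converge for all polynomials $p$ in the $b(f)$ and $b(f)^*$. The limit is a positive functional $\phi_B$ on the algebra of canonical anticommutation relations over $L^2(\R)$. Let $\phi$ be the state obtained in the same way with $B$ omitted. Define $0\le\mathsf G\le1$ by $\phi(b(f)^*b(g))=\langle g,\mathsf Gf\rangle$.

The operator $h$ is essentially self-adjoint on $C_c^\infty(\R)$ and has no eigenvalues. Its spectral projection onto $(-\infty,0)$ is $K_{\Ai}$. By Lemma \ref{lem:ineq}, on the domain of $h$,
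\[
\Re\langle hf,\mathsf Gf\rangle\le0,\qquad\Re\langle hf,(1-\mathsf G)f\rangle\ge0 .
\]
Suppose $f$ has compact spectral support in $(0,\infty)$. Then $\langle e^{-sh}f,\mathsf Ge^{-sh}f\rangle$ is nondecreasing in $s$ and tends to $0$, so $\mathsf Gf=0$. In the same way $(1-\mathsf G)f=0$ if the spectral support is in $(-\infty,0)$. Thus $\mathsf G=K_{\Ai}$.

A state whose two-point operator is a projection is the associated Fock state, which is quasi-free and pure \cite{BR}. Since $0\le\phi_B\le\|B\|\phi$, purity gives $\phi_B=\phi_B(1)\phi$. By Lemma \ref{lem:left} and Proposition \ref{prop:spin},
\begin{equation}\label{prod}
\phi_B=\omega_{\rm c}(B)\,\phi .
\end{equation}

We now pass from polynomials to the point process. Let $\theta\in C_c^\infty(\R)$ with $0\le\theta\le1$, and write $\theta$ also for multiplication by $\theta(\eps y)$. Let $Q_M$ be the projection onto the first $M$ Dirichlet modes of a lattice interval which, after rescaling, converges to an open interval containing the support of $\theta$. With $\Gamma$ and $\d\Gamma$ the two second quantizations,
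\[
0\le\Gamma(1-\theta Q_M\theta)-\Gamma(1-\theta^2)\le\d\Gamma\big(\theta(1-Q_M)\theta\big).
\]
On that interval $1-Q_M\le C(M\eps)^{-2}(-\Delta)$. By \eqref{kinb}, the right side therefore has expectation $\mathcal O(M^{-2})$ in $\psi_s$.

For fixed $M$, the operator $\Gamma(1-\theta Q_M\theta)$ is a polynomial in the $b(f)$ and $b(f)^*$, up to $o(1)$ in norm. Its expectation in $\phi$ is $\det(I-Q_M\theta K_{\Ai}\theta Q_M)$, with $Q_M$ now the continuum projection. We use \eqref{prod} and let $M\to\infty$. Since $\theta K_{\Ai}\theta$ is trace class, this gives
\[
\lim_{L\to\infty}\Big\langle\prod_i\big(1-\theta^2(\eps x_i)\big)\,B\Big\rangle=\det\big(I-\theta K_{\Ai}\theta\big)\,\omega_{\rm c}(B).
\]
The limit does not depend on the subsequence. So the law of $\{\eps x_i\}$, weighted by $B$, converges to $\omega_{\rm c}(B)$ times the law of the Airy process. By Lemmas \ref{lem:left} and \ref{lem:right} the variables $\eps x_1,\ldots,\eps x_m$ are tight, and hence the first $m$ points converge jointly. Linearity in $B$ completes the proof of Theorem \ref{thm:edge}.

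\subsection{Proof of Corollary \ref{cor:up}}
The event $\eps x^\uparrow\le x$ is the disjoint union, over $k\ge0$, of the events that $\eps x_k>x\ge\eps x_{k+1}$ and that the first $k$ spins are down. By Theorem \ref{thm:edge} and \eqref{efp}, the probability of the $k$-th event tends to $2^{-k^2}\textnormal{Prob}(\mathcal N(x)=k)$. By Lemma \ref{lem:right} the sum over large $k$ is uniformly small. This proves the first formula in \eqref{Fup}. For the second, note that $2^{-k^2}$ is the characteristic function of a centered Gaussian of variance $2\ln2$. The determinant identity in \eqref{TW} holds for all complex $\gamma$.

\section{Left tail asymptotics -- proof of Theorem \ref{thm:tail}}\label{sec:tail}

Put $t=(-x)^{3/2}$, $\gamma=1-e^{-v}$ and $\varkappa_c=\frac23\sqrt2$. With $M=(2+2\km^2)^{-1/2}$ define
\begin{equation}\label{ell}
\varkappa=\frac{4M}3\left[E'-\frac{2\km^2}{1+\km^2}K'\right],\qquad\nu=\frac{4M}{3\pi}\left[E-\frac{1-\km^2}{1+\km^2}K\right],\qquad\eta=\left(\frac{1-\km^2}{1+\km^2}\right)^2 .
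\end{equation}
As $\eta$ increases from $0$ to $1$, $\varkappa$ increases from $0$ to $\varkappa_c$ and $\nu$ decreases from $\frac2{3\pi}$ to $0$; see Appendix \ref{app}. We regard $\km,\nu,\eta$ as functions of $\varkappa$, and set $\nu=0$, $\eta=1$ for $\varkappa\ge\varkappa_c$.

We use the following two results of \cite{B} (Theorems 1.10 and 1.12 of the arXiv version). First, for fixed $\delta>0$ and uniformly in $0<v/t\le\varkappa_c-\delta$,
\begin{equation}\label{B1}
u(x;\gamma)=\sqrt{-\frac x2}\,\frac{1-\km}{\sqrt{1+\km^2}}\,\operatorname{cd}\left(2t\nu K\Big(\frac{1-\km}{1+\km}\Big),\frac{1-\km}{1+\km}\right)+\mathcal O\big(t^{-\frac1{15}}\big),
\end{equation}
where $\km$ and $\nu$ are evaluated at $\varkappa=v/t$. Second, uniformly for large $t$ and $v\ge\varkappa_ct$,
\begin{equation}\label{B2}
u(x;\gamma)=\sqrt{-\frac x2}\,\Big(1+\mathcal O\big(t^{-\frac12}\big)\Big).
\end{equation}

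\begin{lem}\label{lem:ld}
As $x\to-\infty$, uniformly for bounded $\varkappa\ge0$,
\[
\ln F\big(x;1-e^{-\varkappa t}\big)=-t^2\big(\mathcal R(\varkappa)+o(1)\big),\qquad\mathcal R=\frac\eta{12}+\frac{\varkappa\nu}2 .
\]
\end{lem}

\begin{proof}
Fix $\varkappa>0$ with $\varkappa\ne\varkappa_c$, and put $v=\varkappa t$. By \eqref{TW} and the Painlev\'e equation,
\[
\mathcal Q(y)\equiv\partial_y\ln F(y;\gamma)=\int_y^\infty u^2=(u')^2-yu^2-u^4 ,
\]
and this is nonnegative and nonincreasing in $y$. Let $y=\xi x$ with $0<\xi\le1$, and $\varkappa_\xi=\varkappa\xi^{-3/2}$. We claim that
\begin{equation}\label{Qlim}
\mathcal Q(y)=\tfrac14y^2\big(\eta(\varkappa_\xi)+o(1)\big),\qquad\varkappa_\xi\ne\varkappa_c .
\end{equation}
For $\varkappa_\xi>\varkappa_c$ this follows by integrating \eqref{B2}, because $\mathcal Q$ at a fixed point is bounded uniformly in $\gamma\in[0,1]$.

For $\varkappa_\xi<\varkappa_c$ we use \eqref{B1}. At fixed $v$, the phase $t\nu(v/t)$ has $t$-derivative at least $\nu>0$. So on either side of $y$, at distance $o(|y|)$, the elliptic function runs from one zero through the value $1$ to the next zero. Between these zeros $u$ has a local maximum, where
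\[
u'=0,\qquad u^2=-\frac y2\,\frac{(1-\km)^2}{1+\km^2}\,(1+o(1)).
\]
At such a point $\mathcal Q=-yu^2-u^4=\frac14y^2(\eta+o(1))$. Monotonicity of $\mathcal Q$ now gives \eqref{Qlim}.

By dominated convergence,
\[
-t^{-2}\ln F(x;\gamma)\to\frac14\int_0^1\xi^2\eta(\varkappa_\xi)\,\d\xi .
\]
Appendix \ref{app} shows that $\mathcal R'=\nu$. Hence $\frac{\d}{\d\xi}[\xi^3\mathcal R(\varkappa_\xi)]=\frac14\xi^2\eta(\varkappa_\xi)$, and the limit equals $\mathcal R(\varkappa)$. The convergence is uniform because $F$ is monotone in $\varkappa$ and $\mathcal R$ is continuous with $\mathcal R(0)=0$.
\end{proof}

Let $\E_v$ denote expectation under the law of $\mathcal N=\mathcal N(x)$ tilted by $e^{-v\mathcal N}$. Completing the square, for every $v\ge0$,
\[
F_\uparrow(x)=F(x;1-e^{-v})\,e^{\frac{v^2}{4\ln2}}\,\E_v\Big[2^{-(\mathcal N-\frac v{2\ln2})^2}\Big].
\]
The last factor is at most $1$. For a lower bound choose $v$ with $\E_v\mathcal N=v/(2\ln2)$. This is possible because $\E_v\mathcal N$ decreases in $v$. Since $\E\mathcal N=\operatorname{tr}K_{\Ai}|_{L^2(x,\infty)}=\mathcal O(t)$, we have $v=\mathcal O(t)$.

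By \eqref{TW}, $\mathcal N$ is distributed as a sum of independent Bernoulli variables, whose means are the eigenvalues of $K_{\Ai}$ on $(x,\infty)$. It remains such a sum after tilting, so its tilted variance is at most $\E_v\mathcal N=\mathcal O(t)$. By Jensen's inequality the last factor is then at least $e^{-\mathcal O(t)}$. Lemma \ref{lem:ld} now gives
\[
\ln F_\uparrow(x)=-t^2\max_{\varkappa\ge0}\left(\mathcal R(\varkappa)-\frac{\varkappa^2}{4\ln2}\right)+o(t^2).
\]
Since $\mathcal R'=\nu$ is nonincreasing, the maximum is attained at the unique solution of $\varkappa=2\nu\ln2$. By \eqref{ell} this equation is \eqref{kstar}. At that point $\frac{\varkappa\nu}2=\frac{\varkappa^2}{4\ln2}$, so the maximum equals $\eta/12$. Theorem \ref{thm:tail} follows.

\begin{appendix}
\section{An identity for complete elliptic integrals}\label{app}

With $m=\km M$, the quantities \eqref{ell} are the period integrals \cite{B}
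\[
\varkappa=8\int_m^M\sqrt{\tfrac\eta{16}-\big(\mu^2-\tfrac14\big)^2}\,\d\mu,\qquad\nu=\frac4\pi\int_{-m}^m\sqrt{\big(\mu^2-\tfrac14\big)^2-\tfrac\eta{16}}\,\d\mu ,
\]
where $\frac\eta{16}-(\mu^2-\frac14)^2=(M^2-\mu^2)(\mu^2-m^2)$. Differentiation gives
\[
\frac{\d\varkappa}{\d\eta}=\frac{K'}{4M}>0,\qquad\frac{\d\nu}{\d\eta}=-\frac K{4\pi M}<0 .
\]
By \eqref{ell} and Legendre's relation,
\[
\nu\frac{\d\varkappa}{\d\eta}-\varkappa\frac{\d\nu}{\d\eta}=\frac{EK'+E'K-KK'}{3\pi}=\frac16 .
\]
This is equivalent to $\frac{\d}{\d\eta}\big(\frac\eta{12}+\frac{\varkappa\nu}2\big)=\nu\frac{\d\varkappa}{\d\eta}$, that is, to $\mathcal R'(\varkappa)=\nu$.
\end{appendix}

\end{document}
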